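# Transcendence and algebraic independence of special values of Goss L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every special value of the Goss $L$-function of a nonzero Anderson motive in the range of convergence is transcendental, for any coefficient ring and over any global base field. We then show that the noncritical values of simple motives satisfy no algebraic relations other than the Frobenius relations. In particular, the $L$-values at all nonnegative integers of a Drinfeld module of rank at least 2 over the rational function field are algebraically independent. We also extend the Chang–Yu theorem on zeta values to every curve, and we prove the Caruso–Gazda conjecture in nonzero weight outside an explicit finite set of places.

## 1. Introduction

### 1.1 Setting

Let $X/\mathbb F_q$ be a smooth projective geometrically connected curve in characteristic $p$, with function field $Q$. Let $A$ be the ring of functions regular outside a closed point $\infty$, and put $k=\overline Q$. Transcendence and algebraic independence are over $k$ unless stated otherwise. We write $x\sim y$ for $x\in k^\times y$.

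Let $F/Q$ be a finite extension. An *$A$-motive* $\mathbf M$ over $F$ is a finite projective $A\otimes F$-module with a Frobenius-semilinear operator $\tau$, defined away from the diagonal, whose linearization is an isomorphism there. At almost every place $x$ of $F$, of degree $d_x$, the operator $\tau^{d_x}$ on the reduction has characteristic polynomial over $Q$. Its roots $\lambda_{x,i}\in k$ are units outside $\infty$ and the prime below $x$. For an Artin representation $\rho:G_F\to \mathrm{GL}_n(\overline{\mathbb F}_q)$ put
$$L_S(\mathbf M,\rho,T)=\prod_{x\notin S}\prod_i\det\big(1-\lambda_{x,i}\,\rho(\mathrm{Frob}_x)T^{d_x}\big)^{-1}.$$

Call $\mathbf M$ *pure of weight $\kappa$* if $|\lambda_{x,i}|_\infty=q^{\kappa d_x}$ for almost all $x$. Call it *convergent* if $|\lambda_{x,i}|_\infty\to0$ as $d_x\to\infty$. In the convergent case, for a large finite set $S$, the product converges at $T=1$ to a nonzero number $L(\mathbf M,\rho)$, well defined up to $\sim$.

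The dual of the motive of an abelian Anderson module $E$ is convergent, and it gives Taelman's $L$-value of $E$ [Ta, CGL]. For $A=\mathbb F_q[t]$ its Carlitz twists give Goss's values $L(E^\vee,\rho,n)$, $n\ge0$. We omit $\rho$ when it is trivial. For the Carlitz module $C$ we have $L(C^\vee,n)=\zeta(n+1)$, and $\tilde\pi$ denotes the Carlitz period.

### 1.2 Previous results

* Yu [Yu] proved that the Carlitz zeta values are transcendental, and Chang–Yu [CY] found all their algebraic relations. Goss asked for the extension to general $A$. Green–Ngo Dac [GND] treated elliptic curves. Lutes–Papanikolas [LP] treated certain Dirichlet $L$-values at $s=1$.
* The class formulas of Taelman, Fang, Anglès–Ngo Dac–Tavares Ribeiro and Caruso–Gazda–Lucas [Ta, Fa, ANT, CGL] express $L$-values as regulators. Huang [Hu] applied Fang's formula to Rankin–Selberg convolutions of Drinfeld modules.
* For a Drinfeld module $\phi$ over the rational function field, Gezmiş–Namoijam [GN] proved the transcendence of its $L$-values, following [CEP]. Ye [Ye] proved that of $L(\phi^\vee,\rho,n)$. He conjectured the same over finite extensions [Ye, Conjecture 1.3]. For the general transcendence problem see [GN, Remark 1.2].
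* Caruso–Gazda [CG] conjectured that, for a $t$-motive with good reduction, the order of vanishing at $T=1$ of its $v$-adic $L$-series is independent of the finite place $v$. For $v$-adic algebraic independence of Carlitz polylogarithms see [V].

To my knowledge, the algebraic independence of the $L$-values at different integers of a general Drinfeld module was open.

### 1.3 New results

**Theorem A.** *For all $A$, $F$, all $\rho\neq0$ and every convergent $\mathbf M\ne0$, the value $L(\mathbf M,\rho)$ is transcendental.*

No purity, uniformizability or effectivity is assumed. This proves Ye's conjecture and covers every abelian Anderson module.

**Theorem B.** *Let $A=\mathbb F_q[t]$.*

1. *Let $\phi_1,\dots,\phi_s$ be Drinfeld modules over $Q$ of rank at least $2$, pairwise non-isogenous over $Q$. Then all the following numbers are algebraically independent:*
$$\tilde\pi,\qquad \zeta(n)\ \ (n\ge1,\ p\nmid n,\ (q-1)\nmid n),\qquad L(\phi_i^\vee,n)\ \ (1\le i\le s,\ n\ge1).$$
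2. *Let $E$ be a pure abelian $t$-module over $Q$ of dimension $d$ and rank $r$, with $0<d<r$ and $\gcd(d,r)=1$. Then the $L(E^\vee,n)$, $n\ge0$, are algebraically independent. Examples are Drinfeld modules of rank at least $2$, and tensor products of two such modules of coprime ranks.*
3. *Take any family of values $L(E^\vee,\rho,n)$ and Artin values $L(\rho,n)$, with $n\ge1$ and arbitrary $F$, $\rho$ and abelian $E$. If it is multiplicatively independent modulo $k^\times$, it is algebraically independent.*
4. *Huang's convolution values $L(\boldsymbol\mu_\phi\times\boldsymbol\mu_\psi,n)$ are transcendental for all $n\ge0$.*

For general $A$, let $I\mapsto[I]\in k^\times$ be Goss's ideal exponentiation. It is a homomorphism with $[aA]=a/\mathrm{sgn}(a)$. Put $\zeta_A(n)=\sum_{0\neq I\subset A}[I]^{-n}$ and $n_0=q^{\deg\infty}-1$.

**Theorem C.** *For every $A$, the numbers $\zeta_A(n_0)$ and $\zeta_A(n)$, for $n\ge1$ with $p\nmid n$ and $n_0\nmid n$, are algebraically independent.*

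Together with $\zeta_A(pn)=\zeta_A(n)^p$ and the Euler–Carlitz relations $\zeta_A(jn_0)\sim\zeta_A(n_0)^j$ [Go, Ch. 8], this determines all relations.

**Theorem D.** *Let $A=\mathbb F_q[t]$.*

1. *Let $\mathbf M$ over $Q$ be convergent, or pure of nonzero weight. Let $v,v'\in S$ be finite places of good reduction at which $1$ is not a Frobenius eigenvalue; this excludes only finitely many places. Then $L_S(\mathbf M,T)$ has the same order at $T=1$ over $\mathbb C_v$ and over $\mathbb C_{v'}$.*
2. *Let the $\phi_i$ be as in Theorem B(1), with good reduction at $v$. The leading coefficients at $T=1$ of the $v$-adic $L$-series of the twists $\phi_i^\vee(n)$, $n\ge0$, are algebraically independent.*

All of these follow from Theorem 2.2. We do not treat weight zero. Critical values are shown to be periods, and we determine their mutual relations only in the cases stated above.

**Method.** We write the $L$-series as a determinant of residues of Mahler functions (§§3–4). The nontrivial columns are algebraically independent, by difference Galois theory and Fernandes's version of Nishioka's theorem (§5).

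The use of Mahler's method for Carlitz zeta values is due to Denis (see [Fe]). The deformation in $T$ follows the idea of the Stark units of Anglès–Tavares Ribeiro [AT]. The finite-rank perturbation in §3 is modelled on the Milnor–Thurston kneading determinant. The Kummer argument in §5 follows ideas of Bashmakov, Ribet and Hardouin.

## 2. The main theorem

Choose a separating element $t\in A$, so that $k=\overline{\mathbb F_q(t)}$. Let $z$ be a second variable, and put $K=\mathbb F_q(z)$. We identify the places of $K$ with those of $\mathbb F_q(t)$. For each place $v$, extend $|\cdot|_v$ to $k$ and let $\mathbb C_v$ be the completion.

Let $\sigma$ be the $k$-linear map $f(z)\mapsto f(z^q)$. The principal ideal domain $\mathcal O=k\otimes_{\mathbb F_q}K$ consists of the rational functions whose finite poles lie in $\overline{\mathbb F}_q$.

A **$\tau$-module** $M$ of rank $r$ is $k(z)^r$ with an operator
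$$\tau f=\Phi\,\sigma f,\qquad \Phi\in \mathrm{GL}_r\big(\mathcal O[1/(z-t)]\big).$$
Morphisms are $k(z)$-linear maps commuting with $\tau$. For any square matrix $\Phi$ write $\Phi_n=\Phi\cdot\sigma\Phi\cdots\sigma^{n-1}\Phi$.

**Lemma 2.1.**

(a) *The matrix of a morphism has entries in $\mathcal O$.*

(b) *In a suitable $\mathcal O$-basis, $\Phi$ is block triangular with simple $\tau$-modules on the diagonal. These are the constituents of $M$.*

(c) *Let $\mathcal K$ be the perfect closure of $k(z)$. Morphisms and $\tau$-stable subspaces over $\mathcal K$ are defined over $k(z)$. So are solutions $y\in\mathcal K^r$ of $(1-\tau)y=b$ with $b\in k(z)^r$.*

*Proof.* (a) If $G\Phi=\Phi'\sigma G$ and $c\notin\overline{\mathbb F}_q\cup\{t\}$, then $G$ has a pole at $c$ exactly when it has one at $c^q$. One pole outside $\overline{\mathbb F}_q$ would therefore give infinitely many.

(b) Intersect a composition series with $\mathcal O^r$.

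(c) Iterating the defining equation expresses the object through its image under $\sigma^n$. That image is defined over $k(z)$ for large $n$. ∎

**Invariants at $t$.** Let $(z-t)^{e_1},\dots,(z-t)^{e_r}$, with $e_1\le\dots\le e_r$, be the elementary divisors of $\Phi^{-1}$ at $t$. We call the $e_i$ the *exponents* of $M$. Put $\deg M=\sum e_i$ and $\mu(M)=\deg M/r$. For $m\ge1$ with $q^m\ge e_r$, put
$$H=\{x\in k^r:\Phi_mx\text{ is regular at }t\},\qquad w(M)=r-\dim H .$$
If $G$ is regular at $t^{q^m}$, then $\sigma^mG$ is constant modulo $(z-t)^{q^m}$. Hence $w(M)$ depends neither on $m$ nor on the basis.

The principal parts at $t$ of the columns of $\Phi_m$ span a $k$-space of dimension $w(M)$. They also generate a module isomorphic to $\bigoplus_{e_i>0}k[z]/(z-t)^{e_i}$. Thus
$$\#\{i:e_i>0\}\le w(M)\le\sum_{e_i>0}e_i. \tag{1}$$

**$L$-series.** Let $S$ be a finite set of primes of $\mathbb F_q[z]$, containing those at whose roots $\Phi$ or $\Phi^{-1}$ has a pole. Put
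$$L_S(M,T)=\prod_{\mathfrak p\notin S}\det\big(1-T^{d}\Phi_d(\alpha)\big)^{-1}\in k[[T]],$$
where $d=\deg\mathfrak p$ and $\alpha$ is a root of $\mathfrak p$. The eigenvalues of $\Phi_d(\alpha)$ are the *Frobenius eigenvalues* at $\mathfrak p$.

This series is entire on $\mathbb C_v$ for $v\in S\cup\{\infty\}$. This goes back to Taguchi and Wan, and it also follows from §§3–4. Let $L_v^*(M)$ be its leading Taylor coefficient at $T=1$. Up to $\sim$, it is independent of $S$ and of the basis, and it is the product of the values of the constituents.

Let $M^{[e]}$ be obtained by raising the entries of $\Phi$ to the power $p^e$. This preserves $w$, multiplies the exponents by $p^e$, and gives $L_v^*(M^{[e]})\sim L_v^*(M)^{p^e}$. Call $M$ and $N$ **related** if $M^{[e]}\cong N^{[e']}$ for some $e,e'\ge0$.

**Periods.** Let $\mathcal L_v=\prod_\alpha k((x_\alpha))$. For finite $v$, $\alpha$ runs over the roots of $v$ and $x_\alpha=z-\alpha$. For $v=\infty$ there is one factor, with $x_\infty=1/z$. The map $\sigma$ extends to $\mathcal L_v$ and permutes the factors cyclically. Put
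$$\Omega_v(M)=\{\omega\in\mathcal L_v^r:\tau\omega=\omega\},\qquad r_v(M)=\dim_k\Omega_v(M).$$
By Lemma 4.1, each such $\omega$ converges $v$-adically at $t^{q^n}$ for large $n$. Let $\mathcal P_v\subset\mathbb C_v$ be the field generated over $k$ by the coordinates of these values, for all simple $M$ of nonzero degree.

A simple $M$ of nonzero degree is **admissible at $v$** if one of the following holds:

* (I) $v=\infty$ and $L_S(M,1)\ne0$ for some $S$;
* (II) $\Omega_v(M)=0$.

It is **critical** if $r_v(M)=w(M)$. This is the analogue of Deligne's condition. For arbitrary $M$, put $\mathrm{wt}(M)=\sum w(N)\mu(N)$, summed over the constituents $N$.

**Theorem 2.2.**

1. *If $M$ is admissible at $v$, then $r_v(M)\le w(M)$. If it is also critical, then $L_v^*(M)\in\mathcal P_v$.*
2. *If $M_1,\dots,M_s$ are admissible at $v$, noncritical and pairwise unrelated, then the $L_v^*(M_i)$ are algebraically independent over $\mathcal P_v$.*
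3. *Suppose all constituents of $M_1,\dots,M_s$ are admissible at $\infty$ and the $\mathrm{wt}(M_i)$ are distinct. Then the $L^*_\infty(M_i)$ are linearly independent over $k$. The zero module, with value $1$, is allowed.*
4. *If $M$ is simple of nonzero degree, $v,v'\in S\cup\{\infty\}$ and $\Omega_v(M)=\Omega_{v'}(M)=0$, then $L_S(M,T)$ has the same order at $T=1$ over $\mathbb C_v$ and $\mathbb C_{v'}$.*

## 3. A determinant formula

Fix $m$ as above, the same for all modules under consideration. Put
$$u=t^{q^m},\qquad u_n=u^{q^n},\qquad h=\prod_{\mathfrak p\in S}\mathfrak p,\qquad R=k[z,1/h].$$
Choose $\nu$ so that $P=h^{(q-1)\nu}(u-z^{q^m})\Phi$ is a polynomial matrix divisible by $h$. Then
$$\Psi:=\frac{P}{u-z}=\frac{\sigma\gamma}{\gamma}\,\Phi,\qquad\text{where }\gamma=h^\nu\prod_{i=0}^{m-1}(u-z^{q^i}).$$
**In §§3–6 we rescale coordinates by $\gamma$, so that $\tau=\Psi\sigma$.**

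The only finite pole of $\Psi$ is a simple pole at $u$. The matrices $P(u)$ and $\Psi(u_n)$, $n\ge1$, are invertible. The Euler factors of $\Psi$ equal those of $\Phi$ outside $S$, and equal $1$ on $S$.

Write $\operatorname{res}$ for the residue at $z=u$, and put $\mathcal B=(z-u)^{-1}R^r$. Let $\mathcal F_v$ be the space of series $f=\sum f_jT^j$, with $f_j\in k(z)^r$, such that
$$(1-T\tau)f\in\mathcal B[T]\qquad\text{and}\qquad f_j\to0\text{ in the formal topology of }\mathcal L_v^r.$$
For such $f$ put $\operatorname{res}f=\sum(\operatorname{res}f_j)T^j$ and $y_v(f)=\sum f_j\in\mathcal L_v^r$. Finally put
$$\mathcal H=z^{-1}k[[1/z]]^r,\qquad \mathcal U=\{y\in\mathcal H:(z-u)(1-\tau)y\in k[z]^r\}.$$

**Proposition 3.1.** *There are $a\in k[T]$ and $f^1,\dots,f^r$, lying in $\mathcal F_v$ for every $v\in S\cup\{\infty\}$, such that*
$$L_S(M,T)=a(T)\det(\operatorname{res}f^1,\dots,\operatorname{res}f^r). \tag{2}$$
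*Moreover $y_\infty(f^i)\in\mathcal U$. If $a(1)\ne0$, then $\dim\mathcal U\le r$.*

*Proof.* This is a formal identity, so we may use $|\cdot|_\infty$ to prove it.

*Step 1: the trace formula.* Let $\Psi=\sum\psi_lz^l$ be the expansion at $0$, and let $B_n$ be the block matrix $(\psi_{qj-i})_{1\le i,j\le n}$. We claim that, coefficientwise,
$$L_S(M,T)=\lim_n\det(1-TB_n). \tag{3}$$

For a polynomial matrix $\Psi$, the Euler product over all primes equals $\det(1-TB_n)$ for all large $n$. This is Anderson's trace formula [An]; here is Dwork's argument for it. Lift $\Psi$ to the Witt ring $W(k)$ and put $\tilde B=(\tilde\psi_{qj-i})_{0\le i,j\le n}$. Summing over roots of unity gives
$$\sum_{\alpha^{q^d-1}=1}\operatorname{tr}\tilde\Psi_d(\alpha)=(q^d-1)\operatorname{tr}\tilde B^d .$$
So the lifted Euler product over $\mathfrak p\ne z$ is $\det(1-T\tilde B)/\det(1-qT\tilde B)$. Modulo $p$ this becomes $\det(1-T\psi_0)\det(1-TB_n)$. The Euler factor at $z$ cancels the first factor.

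For our $\Psi$, apply this to the truncations of its Taylor series. Let $\|\cdot\|$ be the Gauss norm of a radius $\varrho$ with $1<\varrho<|u|$. A term of a principal minor of $B_n$ with block indices $i_1,\dots,i_s$ is bounded by $\|\Psi\|^s\varrho^{-(q-1)(i_1+\dots+i_s)}$. This bound is uniform in the truncation, so the limits can be interchanged. This proves (3).

*Step 2: moving the expansion to infinity.* Let $\Psi=\sum\psi'_lz^l$ be the expansion at $\infty$, and put $B'_n=(\psi'_{qj-i})_{1\le i,j\le n}$. Since $\Psi-P(u)/(u-z)$ is a polynomial, $\psi_l-\psi'_l=P(u)u^{-l-1}$ for all $l\in\mathbb Z$. Hence
$$B_n=B_n'+\mathbf x_n\mathbf y_n,$$
where $\mathbf x_n$ is the block column $(u^{i-1}1_r)_i$ and $\mathbf y_n$ is the block row $(u^{-qj}P(u))_j$.

Write $\{f\}$ for $f$ minus its polynomial part, and let $\beta f=\{\tau f\}$ on $\mathcal H$. Choose $D\ge1$ with $\tau(z^{-n}\mathcal H)\subset z^{-n-1}\mathcal H$ for all $n\ge D$. For $n\ge D$, the matrix of $\beta$ on $\mathcal H/z^{-n}\mathcal H$ is $B'_n$. Also $\det(1-TB_n')=\det(1-TB_D')=:\Delta(T)$. Thus
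$$\det(1-TB_n)=\Delta(T)\det\big(1_r-T\mathbf y_n(1-TB_n')^{-1}\mathbf x_n\big).$$

Put $Y_j=\beta^j\big(1_r/(z-u)\big)$ and $Y=\sum Y_jT^j$. The column $(B'_n)^j\mathbf x_n$ lists the first $n$ coefficients of $Y_j$ at $\infty$. Each $Y_j$ is rational with poles among the $u^{1/q^i}$, $i\ge0$, so this expansion converges at $u^q$. Therefore
$$\mathbf y_n(B'_n)^j\mathbf x_n\longrightarrow P(u)Y_j(u^q)=-\operatorname{res}Y_{j+1}.$$
Since $\operatorname{res}Y_0=1_r$, we obtain $L_S(M,T)=\Delta(T)\det(\operatorname{res}Y)$.

*Step 3: clearing denominators.* Let $\Pi=(1-TB'_D\mid-\mathbf x_D)$, an $rD\times(rD+r)$ matrix over $k[T]$. Choose $\Xi\in \mathrm{SL}_{rD+r}(k[T])$ with $\Pi\Xi=(\Pi_1\mid0)$, where $\Pi_1$ is square. Let $\binom{c'}{c}$ be the last $r$ columns of $\Xi$, with $c$ of size $r\times r$. Put $a=\det\Pi_1$.

Append the rows $(0\mid1_r)$ to $\Pi$, multiply by $\Xi$ and take determinants. This gives $\Delta=a\det c$. So (2) holds with the $f^i$ equal to the columns of $Yc$.

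We have $(1-T\beta)Yc=c/(z-u)$. Modulo $z^{-D}\mathcal H$, the series $Yc$ equals $c'$, which is polynomial in $T$. So each column $f$ satisfies $f_j\in z^{-D}\mathcal H$ and $f_{j+1}=\beta f_j=\tau f_j$ for large $j$. It follows that $(z-u)(1-T\tau)f\in k[z,T]^r$ and that $f_j\to0$ at $\infty$. The $f_j$ are regular at the roots of $h$, where $\Psi$ vanishes, so $f_j\to0$ there too.

Finally, let $y\in\mathcal U$. Then $(1-\beta)y=c_0/(z-u)$ for some $c_0\in k^r$, and $(y\bmod z^{-D}\mathcal H,\ c_0)$ lies in $\ker\Pi(1)$. This pair determines $y$, because $1-\beta$ is injective on $z^{-D}\mathcal H$. If $a(1)\neq0$, the kernel has dimension $r$. ∎

**Lemma 3.2.** *Let $g\in k(z)^r$ with $(1-\tau)g\in\mathcal B$. Then $\operatorname{res}g\in H$, and $\operatorname{res}g=0$ implies $g\in R^r$. Conversely, each $x\in H$ is the residue of a rational element of $\mathcal U$.*

*Proof.* If $h(c)\ne0$ and $c\ne t,u$, the pole order of $g$ at $c$ is $q$ times its pole order at $c^q$. There are only finitely many poles. So, apart from roots of $h$, the finite poles lie among the points $c_i=t^{q^{m-i}}$, $0\le i<m$. The pole at $c_0=u$ is at most simple, since $g$ is regular at $u^q$.

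Put $x=\operatorname{res}g$ and $g_0=x/(z-u)$. For $i\geq1$,
$$g-\tau^ig_0=(1-\tau)g+\tau(g-\tau^{i-1}g_0).$$
By induction, $g-\tau^ig_0$ is regular at $c_i$ for $0\le i\le m$. Hence $x=0$ implies $g\in R^r$.

Also $\tau^mg_0$ is regular at $c_m=t$. Now $\tau^mg_0=\Psi_mx/(z^{q^m}-u)$ is $\Phi_mx$ times a scalar that is a unit at $t$. So $x\in H$.

Conversely, given $x\in H$, take the sum over $0\le i<m$ of the principal part of $\tau^ig_0$ at $c_i$. Applying $1-\tau$ to this sum cancels every finite pole except a simple pole at $u$. ∎

## 4. Evaluating local solutions

Let $v\in S\cup\{\infty\}$. For $\epsilon<1$, let $\mathcal D_\epsilon\subset\mathbb C_v$ be the union of the punctured discs $0<|x_\alpha|_v\le\epsilon$. Write $x$ for the coordinate $x_\alpha$ on each disc. Then $x(z^q)=x(z)^q$, and $u_n\in\mathcal D_\epsilon$ for large $n$. For $n\ge1$ put
$$C_n=\operatorname{res}\Psi_n=-P(u)\Psi(u_1)\cdots\Psi(u_{n-1})\in \mathrm{GL}_r(k).$$

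**Lemma 4.1.**

(a) *Let $y\in\mathcal L_v^r$ with $b=(1-\tau)y\in\mathcal B$. Then $y$ has coefficients in a finite extension of $\mathbb F_q(t)$ and converges on some $\mathcal D_\epsilon$. The vector*
$$\operatorname{reg}y=\sum_{j<n}\operatorname{res}\tau^jb+C_n\,y(u_n)$$
*is independent of $n\gg0$. It equals $\operatorname{res}y$ if $y$ is rational.*

(b) *If $f\in\mathcal F_v$, then $\operatorname{res}f$ is entire on $\mathbb C_v$, and its value at $T=1$ is $\operatorname{reg}y_v(f)$.*

*Proof.* Choose $c\ge0$ with $\|\Psi\|\le|x|^{-c}$ near the centres of the discs. If a rational vector $b'$ vanishes to high order at the centres, then $\|b'\|\le|x|^{c+1}$ on some $\mathcal D_\epsilon$. By induction,
$$\|\tau^jb'\|\le|x|^{c+q^j}\quad\text{on }\mathcal D_\epsilon. \tag{4}$$

For (a), approximate $y$ to high order by a rational $g$. Then $y=g+\sum_j\tau^jb'$, where $b'=(1-\tau)(y-g)$ is rational. This gives the first two assertions. Independence of $n$ follows from $y(u_n)=b(u_n)+\Psi(u_n)y(u_{n+1})$. For rational $y$, take residues in $y=\sum_{j<n}\tau^jb+\Psi_n\sigma^ny$.

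For (b), we have $f_{J+j}=\tau^jf_J$ for large $J$, and (4) applies to $f_J$. Now take residues in
$$f=\sum_{j<n}T^j\tau^j(1-T\tau)f+T^n\Psi_n\sigma^nf.\qquad∎$$

## 5. Independence of logarithms

We use two published results.

**Fernandes's theorem** [Fe, Théorème 1.1]. *Let $g_1,\dots,g_n$ be power series in $x$ over a finite extension of $\mathbb F_q(t)$, convergent near $0$ in $\mathbb C_v$. Suppose $g(x^b)=\mathbf A(x)g(x)$, with $b\ge2$ and $\mathbf A\in\mathrm{GL}_n(k(x))$. Let $\xi\in k$ satisfy $0<|\xi|_v<1$, and suppose no $\xi^{b^j}$, $j\ge0$, is a pole of $\mathbf A^{\pm1}$. Then*
$$\operatorname{trdeg}_kk(g(\xi))=\operatorname{trdeg}_{k(x)}k(x)(g(x)).$$

It is stated there at the infinite place. For finite $v$, apply it with $1/v(t)$ in place of $t$.

**Picard–Vessiot theory** [PS, Lemma 1.8, Theorem 1.13]. Consider a perfect field with an automorphism $\sigma$ and algebraically closed constants $k$. A finitely generated $\sigma$-simple algebra over it has constants $k$. Each invertible linear difference system has a Picard–Vessiot ring, which is $\sigma$-simple and generated by a fundamental matrix and its inverse. This ring is reduced, hence separable, and its spectrum is a torsor under a reduced linear algebraic group $\Gamma$ over $k$.

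Consequently its $\Gamma(k)$-invariants are the base field. Likewise, $\Gamma$-stable subspaces and $\Gamma$-maps of solution spaces come from submodules and morphisms over the base field.

Put $H^1(M)=k(z)^r/(1-\tau)k(z)^r$.

**Proposition 5.1.** *Let $M_1,\dots,M_s$ be simple of nonzero degree.*

(a) *Let $y_{ij}\in\mathcal L_v^{r_i}$, for $1\le j\le\ell_i$, with $b_{ij}=(1-\tau)y_{ij}$ in the space $\mathcal B$ of $M_i$. Suppose that for each $i$ the $b_{ij}$ are $k$-linearly independent in $H^1(M_i)$. Suppose that the $M_i$ with $\ell_i>0$ are pairwise unrelated. Then all the coordinates of all the $\operatorname{reg}y_{ij}$ are algebraically independent over $\mathcal P_v$.*

(b) *Let $v=\infty$. Give weight $\mu(M_i)$ to the coordinates of $\operatorname{reg}\omega$, for $\omega\in\Omega_\infty(M_i)$. This defines a grading on the $k$-algebra that they generate.*

*Proof.* Write $\boldsymbol\omega$ for the list of coordinates of bases of the $\Omega_v(M_i)$, and $\mathbf y$ for the list of coordinates of the $y_{ij}$. We may add modules with $\ell_i=0$. So in (a) it suffices to prove independence over $k(\boldsymbol\omega(u_n))$.

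*Step 1: a common ring.* On $\mathcal K$ and on the perfect closure $\mathcal L$ of $\mathcal L_v$, the map $\sigma$ is bijective with constants $k$. Consider the direct sum of the systems $Y=\mathbf A\,\sigma Y$, where $\mathbf A$ runs over
$$\Psi^{(i)}\qquad\text{and}\qquad\begin{pmatrix}\Psi^{(i)}&b_{ij}\\0&1\end{pmatrix}.$$
Here $\Psi^{(i)}$ is the matrix of $M_i$. Let $\mathcal R$ be its Picard–Vessiot ring over $\mathcal K$, with group $\Gamma$. We identify algebraic groups with their $k$-points.

Let $\mathcal R'$ be the quotient of $\mathcal L\otimes_{\mathcal K}\mathcal R$ by a maximal $\sigma$-ideal. Both $\mathcal L$ and $\mathcal R$ are $\sigma$-simple, so they embed in $\mathcal R'$. Let $\varepsilon$ be a primitive idempotent of $\mathcal L$ and $d=\deg v$. Then $\varepsilon\mathcal R'$ is $\sigma^d$-simple and finitely generated over the field $\varepsilon\mathcal L$. So its constants are $k$, and hence the constants of $\mathcal R'$ are $k$.

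Every solution over $\mathcal L$ is therefore a $k$-combination of columns of the fundamental matrix. Thus $\mathcal K[\boldsymbol\omega,\mathbf y]\subset\mathcal L$ embeds in $\mathcal R$.

*Step 2: a central torus.* Let $V_i=\{x\in\mathcal R^{r_i}:\tau x=x\}$, and let $G$ be the image of $\Gamma$ in $\prod\mathrm{GL}(V_i)$. By Lemma 2.1(c), each $V_i$ is irreducible. Hence $G^0$ is reductive.

Let $Z$ be the image of the connected centre of $G^0$ under $x\mapsto\prod_{g\in G/G^0}gxg^{-1}$. It is a central torus of $G$. A character of $G$ that is trivial on $Z$ is trivial on the connected centre of $G^0$, so it has finite order. By Schur's lemma, $Z$ acts on $V_i$ through a character $\chi_i$. We claim that
$$\prod\chi_i^{n_i}=1\ \Longrightarrow\ \sum n_i\mu(M_i)=0. \tag{5}$$
Indeed, for a sufficiently divisible $N>0$, the character $\prod(\det V_i)^{Nn_i/r_i}$ of $G$ is then trivial. So the corresponding tensor product of the $\det M_i$ is the trivial module, which has degree $0$. In particular, every $\chi_i$ is nontrivial.

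*Step 3: the unipotent part is as large as possible.* Let $U=\ker(\Gamma\to G)$ and $W=\bigoplus V_i^{\ell_i}$. The homomorphism
$$U\to W,\qquad g\mapsto(gy_{ij}-y_{ij})_{i,j},$$
has closed $G$-stable image. Suppose it is not surjective. A proper closed subgroup of a vector group is annihilated by a nonzero additive polynomial. So the additive polynomials vanishing on the image form a nonzero $G$-submodule of
$$\bigoplus_{e\ge0}\ \bigoplus_{i}\ \{\lambda^{p^e}:\lambda\in(V_i^{\ell_i})^*\}.$$

The summand indexed by $(e,i)$ is a sum of $\ell_i$ copies of a simple module, the dual of the solution space of $M_i^{[e]}$. The simple modules that occur are pairwise non-isomorphic. For different $i$ this is the hypothesis. For equal $i$ and different $e$, the degrees of the $M_i^{[e]}$ differ.

The submodule therefore contains a simple submodule of a single summand. Take $p^e$-th roots and apply Schur's lemma. We find an $i$ and $(c_j)\neq0$ in $k^{\ell_i}$ such that $y=\sum_jc_jy_{ij}$ is fixed by $U$.

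Then $\kappa(g)=gy-y$ is a cocycle on $G$ with values in $V_i$. Choose $g_0\in Z$ with $\lambda=\chi_i(g_0)\ne1$. From $\kappa(gg_0)=\kappa(g_0g)$ we get $(\lambda-1)\kappa(g)=(g-1)\kappa(g_0)$. So $y-\kappa(g_0)/(\lambda-1)$ is $\Gamma$-invariant. It lies in $\mathcal K^{r_i}$, hence in $k(z)^{r_i}$ by Lemma 2.1(c). Thus $\sum_jc_jb_{ij}=0$ in $H^1(M_i)$, a contradiction.

So $U\to W$ is surjective. A polynomial over $\mathcal K[\boldsymbol\omega]$ that vanishes at $\mathbf y$ therefore vanishes on $\mathbf y+W$. A $k$-basis of $V_i$ is an $\mathcal R$-basis of $\mathcal R^{r_i}$, and $k$ is infinite, so the polynomial is zero. Hence $\mathcal K[\boldsymbol\omega,\mathbf y]$ is a polynomial ring in $\mathbf y$ over $\mathcal K[\boldsymbol\omega]$.

*Step 4: proof of (a).* Consider the kernels of the projections of $\mathcal K[\boldsymbol\omega,\mathbf y]$ to the factors of $\mathcal L$. They are primes with zero intersection, and $\sigma$ permutes them transitively. So they are minimal primes, and hence are extended from $\mathcal K[\boldsymbol\omega]$. Thus, for each $\alpha$, the components $\mathbf y_\alpha$ are algebraically independent over $k(z)(\boldsymbol\omega_\alpha)$.

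Take $n$ large, and take the disc containing $u_n$. The vectors $(1,\boldsymbol\omega_\alpha)$ and $(1,\boldsymbol\omega_\alpha,\mathbf y_\alpha)$ satisfy linear systems for $x\mapsto x^{q^d}$. Their matrices are regular and invertible at all $u_{n+dj}$. After multiplication by a power of $x$, the entries of these vectors are power series.

Apply Fernandes's theorem to both vectors and subtract the transcendence degrees. This shows that $\mathbf y(u_n)$ is algebraically independent over $k(\boldsymbol\omega(u_n))$. Since $C_n$ is invertible, (a) follows.

*Step 5: proof of (b).* Let $I\subset k[z][\mathbf X]$ be the prime ideal of relations among $\boldsymbol\omega$. It is stable under $Z$, so by (5) it is homogeneous for the weights $\mu(M_i)$.

Let $\delta$ be the transcendence degree of $\boldsymbol\omega$ over $k(z)$. Since $z-u_n\notin I$, the homogeneous ideal $I|_{z=u_n}$ has dimension at most $\delta$. It is contained in the prime ideal $J$ of relations among $\boldsymbol\omega(u_n)$, which has dimension $\delta$ by Fernandes's theorem. So $J$ is a minimal prime over a homogeneous ideal, and is itself homogeneous. Finally, $\operatorname{reg}\omega=C_n\omega(u_n)$. ∎

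## 6. Proof of Theorem 2.2

Call vectors $y^1,\dots,y^\ell$ *free* if the $(1-\tau)y^i$ lie in $\mathcal B$ and are linearly independent in $H^1(M)$.

**Case (I).** Since $L_S(M,1)\ne0$, formula (2) and Lemma 4.1 show that $a(1)\ne0$ and that the $\operatorname{reg}y_\infty(f^i)$ are linearly independent. So the $y_\infty(f^i)$ form a basis of $\mathcal U$, and $\operatorname{reg}$ is injective on $\mathcal U$. Moreover $L_\infty^*(M)\sim\det(\operatorname{reg}y^i)$ for any basis $(y^i)$ of $\mathcal U$.

Let $\mathcal U_0$ be the kernel of $1-\tau:\mathcal U\to H^1(M)$. Its elements are sums of a rational vector and an element of $\Omega_\infty(M)$. For $\omega\in\Omega_\infty(M)$ we have $\{\omega\}\in\mathcal U_0$ and $\operatorname{reg}\{\omega\}=\operatorname{reg}\omega$. No nonzero $\omega$ is rational, since $M$ is simple and nontrivial. Hence
$$\mathcal U_0=\big(\mathcal U\cap k(z)^r\big)\oplus\{\Omega_\infty(M)\}.$$
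By Lemma 3.2 and the injectivity of $\operatorname{reg}$, the first summand has dimension $r-w$. The second has dimension $r_\infty$. So $r_\infty\le w$, and
$$L_\infty^*(M)\sim\det\big(\underbrace{\operatorname{reg}y^1,\dots,\operatorname{reg}y^{\ell}}_{\ell=w-r_\infty,\ y^i\text{ free}},\ \operatorname{reg}\omega^1,\dots,\operatorname{reg}\omega^{r_\infty},\ \text{a basis of }H\big). \tag{6}$$
If $M$ is critical, this lies in $\mathcal P_\infty$ and is homogeneous of weight $w(M)\mu(M)$.

**Case (II) and part 4.** Suppose $\Omega_v(M)=\Omega_{v'}(M)=0$; we allow $v=v'$. Among all expressions (2) with $a\in k[T]$ and $f^i\in\mathcal F_v\cap\mathcal F_{v'}$, choose one with $\operatorname{ord}_{T=1}a$ maximal. This is possible because that order is bounded by the order of the nonzero entire function $L_S(M,T)$.

Put $b^i(T)=(1-T\tau)f^i$. After a $k$-linear change of the $f^i$, we may assume that $b^1(1),\dots,b^\ell(1)$ are independent in $H^1(M)$, and that $b^i(1)=(1-\tau)g^i$ with $g^i$ rational for $i>\ell$. The hypothesis gives
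$$y_v(f^i)=g^i\quad\text{and}\quad y_{v'}(f^i)=g^i\qquad(i>\ell).$$

We claim that the vectors $\operatorname{res}g^i\in H$, $i>\ell$, are linearly independent. If not, we may assume $\operatorname{res}g^r=0$. Then $g^r\in R^r$ by Lemma 3.2. Put
$$f'=\frac{f^r-g^r}{1-T}.$$
Its coefficients $\sum_{i\le j}f^r_i-g^r$ tend to $0$ at both $v$ and $v'$. Also
$$(1-T\tau)f'=\frac{b^r(T)-(1-T\tau)g^r}{1-T}\in\mathcal B[T].$$
So $f'\in\mathcal F_v\cap\mathcal F_{v'}$. Since $\operatorname{res}f^r=(1-T)\operatorname{res}f'$, this contradicts maximality.

It follows that $\ell\ge w$. At $T=1$, over either $\mathbb C_v$ or $\mathbb C_{v'}$, the first $\ell$ columns in (2) have algebraically independent entries by Proposition 5.1(a). The other columns are linearly independent vectors in $k^r$. So the determinant is nonzero at both places, and both orders of vanishing equal $\operatorname{ord}_{T=1}a$. This proves part 4, and gives
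$$L_v^*(M)\sim\det\big(\operatorname{reg}y^1,\dots,\operatorname{reg}y^\ell,\ \text{vectors in }k^r\big),\qquad \ell\ge w,\ \ y^i\text{ free}. \tag{7}$$

If $M$ is critical in case (II), then $w=0$, so $\Phi$ is regular at $t$ by (1). The polynomial case of the trace formula, applied to $h^{(q-1)\nu}\Phi$, shows that $L_S(M,T)$ is a polynomial. So $L_v^*(M)\in k$. This completes part 1.

**Part 2.** By (6), (7) and Proposition 5.1(a), each $L_v^*(M_i)$ is a nonzero homogeneous polynomial of positive degree over $\mathcal P_v$ in its own block of algebraically independent variables. The blocks are disjoint, so these polynomials are algebraically independent.

**Part 3.** The values of the critical constituents $N$ are homogeneous of weight $\mathrm{wt}(N)$ in the graded algebra $\mathcal G$ of Proposition 5.1(b). Choose one $N$ from each class of related noncritical constituents. By part 2, the grading extends to $\mathcal G[L_\infty^*(N)^{1/p^\infty}:N]$, with $L^*_\infty(N)$ in weight $\mathrm{wt}(N)$.

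Since $\mathrm{wt}(N^{[e]})=p^e\,\mathrm{wt}(N)$, each $L_\infty^*(M_i)$ is a nonzero homogeneous element of weight $\mathrm{wt}(M_i)$. ∎

## 7. Applications

From now on we use the original matrices $\Phi$.

### 7.1 From $A$-motives to $\tau$-modules

Let $z\in F$ be the image of $t$. An Artin representation $\rho$ corresponds to a module over $\overline{\mathbb F}_q\otimes F$ with everywhere invertible $\tau$ and the same Euler factors [BP, Ch. 10]. Tensor it with $k\otimes_A\mathbf M$.

If $F/K$ is separable, then $F=KF^q$. So restricting scalars from $k\otimes F$ to $\mathcal O$ gives a $\tau$-module $M$. Almost all its Euler factors agree with those of $(\mathbf M,\rho)$, grouped over the primes of $K$, since both are given by $\det_k(1-T\tau)^{-1}$ on the fibres.

If $F/K$ is inseparable, first extend scalars along the $q^e$-th power map $k\otimes F\to k\otimes KF^{q^e}$, with $e$ so large that $KF^{q^e}/K$ is separable. This raises the coefficients of the Euler factors, and hence the $L$-value, to the power $q^e$.

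**Lemma 7.1.** *Suppose that for almost all $\mathfrak p$ the Frobenius eigenvalues of $M$ are units at the places of $k$ not above $\mathfrak p$ or $\infty$. Let $N$ be a constituent of $M$.*

(a) *If they tend to $0$ at every place above $\infty$, then $\deg N>0$ and $N$ is admissible at $\infty$.*

(b) *If they have absolute value $|t|^{-\mu\deg\mathfrak p}$ at every place above $\infty$, then $\mu(N)=\mu$.*

*Proof.* Put $\delta=\deg N$. The determinant of the matrix of $N$ has the form
$$c\,g(z)(t-z)^{-\delta},\qquad c\in k^\times,\ \ g\in\overline{\mathbb F}_q(z)^\times. \tag{8}$$
So the product of the Frobenius eigenvalues of $N$ at $\mathfrak p$ is $c^{\deg\mathfrak p}\,\mathfrak p(t)^{-\delta}$ times a root of unity. Using two different primes, we see that $c$ is a unit at all finite places.

In (a), the product formula gives a place above $\infty$ with $|c|\ge1$. This forces $\delta>0$. For large $S$, the Euler product of $N$ converges to a unit on $|T|_\infty\le1$, so (I) holds.

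In (b), $|c|$ is the same at all places above $\infty$, so it equals $1$. Hence $\delta=\mu\operatorname{rank}N$. ∎

The $\lambda_{x,i}$ are roots of polynomials over $Q$. So (a) applies when $\mathbf M$ is convergent, and (b) applies when $\mathbf M$ is pure.

**Proof of Theorem A.** Every constituent $N$ is admissible and has $\deg N>0$. Hence $w(N)>0$ by (1), and $\mathrm{wt}(M)>0$. By Theorem 2.2(3), $1$ and $L_\infty^*(M)$ are linearly independent over the algebraically closed field $k$. ∎

### 7.2 Proof of Theorem B

Let $M(n)$ be the module with matrix $(t-z)^{-n}\Phi$. Put
$$\vartheta=\prod_{j\ge0}\big(1-t/z^{q^j}\big).$$
Then $\vartheta=(1-t/z)\,\sigma\vartheta$. Carlitz's product formula gives $\vartheta(t^{q^n})^{-1}\sim\tilde\pi$ for $n\ge1$. Thus $\tilde\pi\in\mathcal P_\infty$. It is transcendental by Wade's theorem.

**Part 2.** Let $M$ come from $E^\vee$. By Lemma 7.1(b), every constituent has slope $d/r$. Since $\gcd(d,r)=1$, $M$ is simple, and so is each $M(n)$.

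The exponents of $M$ are nonnegative with sum $d$, so $e_1=0<e_r$. Those of $M(n)^{[e]}$ are the $p^e(e_i+n)$, and they determine both $e$ and $n$. So the $M(n)$ are pairwise unrelated.

Let $n\ge1$, and let $M'$ have matrix $(-z)^{-n}\Phi$. It is simple, and it is admissible by Lemma 7.1(a). Multiplication by $\vartheta^n$ identifies $\Omega_\infty(M(n))$ with $\Omega_\infty(M')$. By Theorem 2.2(1) and (1),
$$r_\infty(M(n))\le w(M')\le d<r=w(M(n)).$$
So $M(n)$ is noncritical for $n\ge1$. Either $M$ is also noncritical, or its value is a transcendental element of $\mathcal P_\infty$. In both cases Theorem 2.2(2) gives the result.

**Part 1.** The modules $M_i(n)$, $n\ge1$, are noncritical by the argument just given. If $M_i(n)$ and $M_j(n')$ are related, the exponents give $e=e'$ and $n=n'$. Taking $p^e$-th roots and using Lemma 2.1(c), we get $M_i\cong M_j$.

By Lemma 2.1(a), the isomorphism has entries in $k\otimes K$. Expand it in an $\mathbb F_q(t)$-basis of $k$ and clear denominators. This gives a nonzero morphism of $t$-motives, hence an isogeny. So $i=j$.

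The value $\zeta(n)$ belongs to $\Phi=(t-z)^{-n}$, which has $w=1$. Comparing orders at $\infty$ in $\tau\omega=\omega$ shows that $r_\infty=0$ unless $(q-1)\mid n$. These modules are pairwise unrelated for $p\nmid n$, and they have rank $1$. Now apply Theorem 2.2(2).

**Part 3.** Here $\Phi^{-1}$ vanishes at $t$. So does each of its diagonal blocks, and every constituent $N$ has $w(N)=\operatorname{rank}N$.

Suppose $N$ is critical, of degree $\delta$. By (6), $L_\infty^*(N)\sim\eta(t^{q^j})$ for large $j$, where $\eta$ is the determinant of a basis of $\Omega_\infty(N)$. By (8), the series $\eta'=\eta\vartheta^\delta$ satisfies
$$\eta'=c\,g\,(-z)^{-\delta}\,\sigma\eta'.$$
Comparing leading coefficients gives $c\in\overline{\mathbb F}_q$. Scale $\eta'$ to have leading coefficient $1$. The equation then determines its coefficients recursively, in some finite field $\mathbb F_{q^b}$. So $\sigma^b\eta'=\eta'^{\,q^b}$, and $\eta'^{\,q^b-1}$ is rational. Hence $L_\infty^*(N)\sim\tilde\pi^{\delta}$.

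By Theorem 2.2(2), every value in the family is therefore, up to $\sim$, a monomial with exponents in $\mathbb Z[1/p]$ in one algebraically independent set. Multiplicatively independent monomials are algebraically independent.

**Part 4.** We use [Hu, Theorem 1]. If the ranks differ, the convolution equals $L((\phi\otimes\psi)^\vee,n)$, and Theorem A applies. If both ranks equal $r\ge2$, it equals
$$L((\phi\otimes\psi)^\vee,n)\big/L(A,\chi_\phi\chi_\psi,rn+2).$$
The denominator belongs to a module with matrix $c(t-z)^{-(rn+2)}$, $c\in\mathbb F_q^\times$. This module has $\mathrm{wt}=rn+2$.

The constituents $N$ of the numerator have slope $(rn+2)/r$. By (1) and block triangularity, $\sum w(N)$ is at least the corank of $\Phi^{-1}(t)$. This corank is at least $r^2-(r-1)^2>r$. So the numerator has larger $\mathrm{wt}$, and Theorem 2.2(3) applies. ∎

### 7.3 Proof of Theorem C

We use a variant of the Drinfeld–Thakur shtuka function. Let $\sigma$ also denote the Frobenius $k$-endomorphism of $X_k$, and let $\xi\in X(k)$ be the point given by $Q\subset k$. Evaluate functions on divisors multiplicatively. For $a\in Q^\times$, viewed as a function on $X_k$, we have $a(\xi)=a$ and $a(\sigma^*V)=a(V)$.

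*Construction.* The endomorphism $\sigma^*-1$ of $\mathrm{Pic}^0(X_k)$ is dual to the Lang isogeny, so it is surjective. For a point $\infty_0$ above $\infty$, we can therefore write
$$\operatorname{div}\varphi=\xi-\infty_0+\sigma^*V-V.$$
We may take $V$ disjoint from $X(\overline{\mathbb F}_q)$. To see this, write its class as a difference of very ample classes defined over a finite extension $k_0$ of $Q$. Then use hyperplanes whose coefficients are linearly independent over $k_0\overline{\mathbb F}_q$.

If $a\equiv1$ at $\infty$, Weil reciprocity gives $\varphi(\operatorname{div}a)=a=[aA]$. So $I\mapsto[I]/\varphi(I)$ is a character of the ray class group modulo $\infty$. It is therefore $c^{\deg I}$ times a character of finite order.

By class field theory, the latter is a rank one Artin representation. As in §7.1, it is given at almost all primes by a function $\varphi'\in\overline{\mathbb F}_q(X)^\times$. Replace $\varphi$ by $c\varphi\varphi'$. Then $\varphi(\mathfrak q)=[\mathfrak q]$ for almost all primes $\mathfrak q$ of $A$, and
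$$\operatorname{div}\varphi=\xi+\sigma^*V-V+D,\qquad \operatorname{supp}D\subset X(\overline{\mathbb F}_q).$$

Let $N_n$ be $k(X)$ with $\tau=\varphi^{-n}\sigma$, viewed over $k(z)$, with the $\mathcal O$-lattice given by $\mathcal O_{X_k}(-nV)$. It is a $\tau$-module with exponents $(0,\dots,0,n)$ and value $\sim\zeta_A(n)$. A power of $[\mathfrak q]$ generates a power of $\mathfrak q$, so Lemma 7.1(a) applies.

*Simplicity and $w=1$.* Let $f\neq0$ lie in the lattice, and measure orders as sections of $\mathcal O_{X_k}(-nV)$. Then
$$\operatorname{ord}_\xi\tau^mf=-n+q^m\operatorname{ord}_{\sigma^m\xi}f,$$
and $\tau^mf$ has no other pole above $t$. For $q^m\ge n$, its principal part depends only on the value of $f$ at $\sigma^m\xi$. So $w(N_n)=1$.

For fixed $f$ and large $m$, the pole has order exactly $n$. So every nonzero submodule has degree at least $n$. A nonzero quotient by it would have degree at most $0$, contrary to Lemma 7.1(a). Thus $N_n$ is simple.

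*Noncriticality.* Suppose $0\ne\omega\in\Omega_\infty(N_n)$. Since $\sigma$ permutes the points above $\infty$ transitively, $\varphi^n=\sigma\omega/\omega$ at each of them. So the part $D_\infty$ of $D$ above $\infty$ satisfies $nD_\infty=\sigma^*D'-D'$, with $D'$ supported above $\infty$.

Let $a\in Q^\times$ be a unit at $\infty$ and congruent to $1$ at the other excluded places. Weil reciprocity gives $a/\mathrm{sgn}(a)=a\cdot a(D_\infty)$. Hence $\mathrm{sgn}(a)^n=1$. Since $\mathrm{sgn}(a)$ is arbitrary, $n_0\mid n$.

So $N_n$ is noncritical when $n_0\nmid n$. Since $\deg N_n=n$, the $N_n$ with $p\nmid n$ are pairwise unrelated. Finally, either $N_{n_0}$ is noncritical, or $\zeta_A(n_0)$ lies in $\mathcal P_\infty$ and is transcendental by Theorem 2.2(3). In both cases Theorem 2.2(2) finishes the proof. ∎

### 7.4 Proof of Theorem D

Good reduction at $v$ provides a basis in which $\Phi$ is invertible at the roots of $v$. Triangularize over the principal ideal domain of rational functions regular at those roots. Each constituent $N$ is then invertible there, and $1$ is not one of its Frobenius eigenvalues at $v$.

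Suppose $0\neq\omega\in\Omega_v(N)$. Then $\operatorname{ord}_\alpha\omega=q\operatorname{ord}_{\alpha^q}\omega$ for every root $\alpha$, so all these orders are zero. Hence $\omega(\alpha)$ is a Frobenius eigenvector with eigenvalue $1$, a contradiction. So $\Omega_v(N)=0$, and likewise $\Omega_{v'}(N)=0$.

By Lemma 7.1, $\deg N\ne0$. Part 1 follows by applying Theorem 2.2(4) to each constituent. We may enlarge $S$ for this, since doing so changes both orders equally.

In part 2, the $M_i(n)$, $n\ge0$, are simple and pairwise unrelated by §7.2. Their Frobenius eigenvalues at $v$ satisfy $|\cdot|_\infty<1$, so $r_v=0<w$. Theorem 2.2(2) applies. ∎
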